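\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\bra}[1]{\langle #1\rangle}

\begin{document}

\title[Steplike potentials and massive fields]
{Soliton resolution for Klein--Gordon equations\\
with a steplike potential, and the final state\\
of a black hole with a massive field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution, in the energy norm, for the bounded
solutions of
\begin{equation*}
  u_{tt}-u_{ss}+v(s)u+N(s,u)=0,
\end{equation*}
where $v$ is a steplike potential vanishing at $-\infty$ and the
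nonlinearity decays in $s$. On the Schwarzschild background, every
radial finite energy solution of the focusing Klein--Gordon equation
with a power $p\ge3$ either blows up in finite time or converges to a
static solution plus a linear wave. We then couple the field to gravity,
and prove that every spherically symmetric black hole of the
Einstein--Klein--Gordon system converges to Schwarzschild, uniformly on
its exterior. No smallness is assumed.
\end{abstract}

\subjclass[2020]{35L71, 35B40, 35Q75, 83C57}
\keywords{steplike potentials, Klein--Gordon equation, soliton
resolution, black holes}
\maketitle

\section{Introduction}\label{sec:intro}

The \emph{soliton resolution conjecture} for the Klein--Gordon equation
on $\R^{n}$,
\begin{equation*}
  u_{tt}-\Delta u+m^{2}u=|u|^{p-1}u,
\end{equation*}
predicts that a global solution with bounded energy norm splits, for
large times, into solitary waves and a free wave. For $m=0$ and the
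energy critical power this is a theorem in the radial case
\cite{DKM}, \cite{JL}; see \cite{Jendrej} for a survey. For $m>0$ it is
open, to our knowledge, even for radial solutions of the cubic equation
on $\R^{3}$.

The mass creates two obstacles. Frequencies below $m$ do not propagate,
so a localized solution might oscillate forever without radiating.
Frequencies close to $m$ propagate arbitrarily slowly, so part of the
energy might spread without becoming a free wave (compare \cite{Tao},
\cite{LiuSoffer} for the Schr\"odinger equation). The known results
require an energy at most slightly above that of the ground state
\cite{NS}, or a damping term \cite{BRS}, or a special nonlinearity, such
as one concentrated at a point \cite{KK}.

In this paper we overcome both obstacles when the mass is replaced by a
\emph{steplike potential}, with limit $0$ at one end of the line and a
positive limit at the other. D'Ancona and Selberg \cite{DS} proved the
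dispersive estimate for the linear Schr\"odinger equation with a
steplike potential. They named nonlinear stability as the purpose of
such a theory, and gave the following motivating example. Let
\begin{equation*}
  g=-F\,dt^{2}+F^{-1}dr^{2}+r^{2}d\Sigma,\qquad F=1-\frac{2M}{r},
  \qquad r>2M>0,
\end{equation*}
be the Schwarzschild metric, where $d\Sigma$ is the metric of the unit
sphere. We add a power to the Klein--Gordon equation of their example:
\begin{equation}\label{eq:KG}
  \square_{g}\phi-m^{2}\phi=\mu|\phi|^{p-1}\phi,\qquad m>0,\quad
  \mu=\pm1 .
\end{equation}
For real radial $\phi$, in the variables $u=r\phi$ and
$s=r+2M\log(\frac{r}{2M}-1)$, this becomes
\begin{equation}\label{eq:main}
  u_{tt}-u_{ss}+v(s)u+N(s,u)=0,\qquad s\in\R,
\end{equation}
with
\begin{equation}\label{eq:vN}
  v=F\Bigl(m^{2}+\frac{2M}{r^{3}}\Bigr),\qquad
  N=\mu w|u|^{p-1}u,\qquad w=Fr^{1-p}.
\end{equation}
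The potential decays exponentially at $-\infty$. At $+\infty$ we have
$v=m^{2}-2Mm^{2}/r+O(r^{-3})$. The Coulomb term is missing from the
expansion given in \cite{DS}, and it is essential below.

The linear theory of this example is well developed. Asymptotic
completeness is due to Bachelot \cite{Bachelot}. The sharp local decay
$t^{-5/6}$ for each angular momentum was proved by Pasqualotto,
Shlapentokh-Rothman and Van de Moortel \cite{PSV}; see also \cite{SV}.
For the defocusing cubic equation, global existence is in
\cite{Nicolas}. We know of no result on the asymptotics in the energy
norm of large solutions of \eqref{eq:KG}.

We study \eqref{eq:main} under the following assumptions, for some
$\delta>0$, $s_{0}\ge1$, $\ell\ge0$ and $\gamma\in\{1,2\}$.
\begin{itemize}
\item[(V)] The potential $v\ge0$ is bounded, and $v\le Ce^{3\delta s}$
for $s\le0$. On $[s_{0},\infty)$ it is positive, $C^{1}$ and
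nondecreasing. If $\gamma=1$, then $v'\ge cs^{-2}$ there, with $c>0$.
\item[(N)] The real function $N$ is measurable in $s$ and $C^{1}$ in
$u$, $N(s,0)=0$, and
\begin{equation*}
  |\partial_{u}N|\le C\bra{u}^{\ell}e^{3\delta s}\quad(s\le0),\qquad
  |\partial_{u}N|\le C\bra{u}^{\ell}\bra{s}^{-2\gamma}\quad(s\ge0).
\end{equation*}
\end{itemize}
No sign is imposed on $N$, which may contain a linear term. The case
$\gamma=2$ covers the pure step $v=m^{2}\mathbf{1}_{s>0}$ with localized
perturbations. The case $\gamma=1$ covers \eqref{eq:vN} for every
$p\ge3$.

Let $X$ be the Hilbert space of real $u\in H^{1}_{loc}(\R)$ with
\begin{equation*}
  \|u\|_{X}^{2}=\int(u_{s}^{2}+vu^{2})\,ds<\infty .
\end{equation*}
A \emph{solution} is a function with $\vec u=(u,u_{t})$ continuous in
time with values in the energy space $\E=X\times L^{2}$. A \emph{static
solution} is a $Q\in X$ with $Q''=vQ+N(s,Q)$. A \emph{linear wave} is a
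solution of \eqref{eq:main} with $N=0$.

\begin{theorem}\label{the:step}
Assume \textup{(V)} and \textup{(N)}, and let $u$ be a solution of
\eqref{eq:main} on $[0,\infty)$ which is bounded in $\E$. Then there
exist a linear wave $u_{+}$ and a compact connected set
$\mathcal{K}\subset X$ of static solutions such that
\begin{equation*}
  \lim_{t\to+\infty}\ \inf_{Q\in\mathcal{K}}
  \|\vec u(t)-(Q,0)-\vec u_{+}(t)\|_{\E}=0 .
\end{equation*}
\end{theorem}

For \eqref{eq:KG} we remove the assumption of boundedness, and we show
that $\mathcal{K}$ is a point. The resulting classification includes the
powers which are energy supercritical on $\R^{3}$.

\begin{theorem}\label{the:schw}
Let $M,m>0$ and $p\ge3$. A solution of \eqref{eq:main}, \eqref{eq:vN}
with arbitrary data in $\E$ either blows up at a finite positive time,
or satisfies
\begin{equation*}
  \lim_{t\to+\infty}\|\vec u(t)-(Q,0)-\vec u_{+}(t)\|_{\E}=0
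\end{equation*}
for a static solution $Q$ and a linear wave $u_{+}$. If $\mu=1$, the
second alternative always holds, with $Q=0$.
\end{theorem}

In the focusing case $\mu=-1$ there are infinitely many static
solutions, by the symmetric mountain pass theorem \cite{AR} and the
compactness property \eqref{eq:compact} below.

Equation \eqref{eq:KG} is the model for a problem in which the field
acts on the metric, namely the Einstein--Klein--Gordon system
\begin{equation}\label{eq:EKG}
  \mathrm{Ric}(g)=2\,d\phi\cdot d\phi+2U(\phi)g,\qquad
  \square_{g}\phi=\nabla U(\phi).
\end{equation}
Here $\phi$ takes values in $\R^{d}$, and $U$ is a smooth function with
\begin{equation}\label{eq:U}
  U(0)=0,\qquad \phi\cdot\nabla U(\phi)>0\ \text{ for }\phi\neq0,
  \qquad U(\phi)\to\infty\ \text{ as }|\phi|\to\infty .
\end{equation}
The main example is $U=\frac12m^{2}|\phi|^{2}$, for a real or complex
field. We write a spherically symmetric metric in null coordinates, and
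define its Hawking mass $\varpi$, by
\begin{equation*}
  g=4e^{\omega}dx\,dy+r^{2}d\Sigma,\qquad
  F=1-\frac{2\varpi}{r}=e^{-\omega}r_{x}r_{y}.
\end{equation*}
The coordinate $y$ is an advanced time and $-x$ is a retarded time.

By a \emph{black hole exterior} we mean a smooth spherically symmetric
solution on a strip $\mathcal{D}=[0,x_{0}]\times[1,y_{*})$, with $r>0$,
such that:
\begin{itemize}
\item[(E1)] $r_{x}>0$, $r_{y}\ge0$, and $\varpi\le M_{\infty}$ for some
constant $M_{\infty}$;
\item[(E2)] $r$ is bounded on the ray $\Hor=\{x=0\}$ (the event
horizon), and unbounded on each ray $x=\mathrm{const}>0$.
\end{itemize}
These properties are what gravitational collapse produces. Consider
regular, spherically symmetric, asymptotically flat data on $\R^{3}$
without anti-trapped spheres, whose development contains a trapped
sphere. The region between the event horizon and an earlier outgoing
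cone, to the future of an ingoing cone, then satisfies (E1) and (E2),
with $M_{\infty}$ the ADM mass. This is due to Dafermos \cite{Daf1},
\cite{Daf2} for real fields, and to Kommemi \cite{Kom} for the complex
Klein--Gordon field.

Since $r_{x}>0$, the metric can be put in Eddington--Finkelstein form
\begin{equation}\label{eq:EF}
  g=-F\beta^{2}d\tau^{2}+2\beta\,d\tau\,dr+r^{2}d\Sigma,\qquad
  \beta=1\ \text{ on }\Hor,
\end{equation}
where $\tau$ is a function of $y$. The Schwarzschild metric corresponds
to $\beta=1$ and $F=1-2M/r$.

\begin{theorem}\label{the:EKG}
Assume \eqref{eq:U}, and consider any black hole exterior solving
\eqref{eq:EKG}. Let $2M$ be the limit of $r$ along $\Hor$.
\begin{enumerate}
\item[(i)] The horizon is future complete, $\tau$ ranges over a half
line, and
\begin{equation*}
  \lim_{\tau\to+\infty}\ \sup_{r}
  \Bigl(|\phi|+|\beta-1|+\Bigl|F-1+\frac{2M}{r}\Bigr|\Bigr)=0,
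\end{equation*}
where the supremum is over the whole ingoing ray in $\mathcal{D}$,
horizon included. Moreover $\phi_{r}\to0$ uniformly for bounded $r$.
\item[(ii)] If $\nabla^{2}U(0)$ is positive definite, then
\begin{equation*}
  \int_{\Hor}|\phi|^{2}d\tau+\iint_{\mathcal{D}}
  \bigl(|\phi|^{2}+|\phi_{\tau}|^{2}+|\phi_{r}|^{2}\bigr)
  \frac{dr\,d\tau}{r^{4}}<\infty .
\end{equation*}
\end{enumerate}
\end{theorem}

For a massless field, convergence to Schwarzschild is due to
Christodoulou \cite{Chr} and, with rates, to Dafermos and Rodnianski
\cite{DR}. For a massive field, Holzegel and Smulevici \cite{HS} treated
small perturbations of Schwarzschild--AdS. In the asymptotically flat
massive case, to our knowledge, convergence was not known even for small
perturbations. In the theory of black hole interiors with massive
fields, decay on the horizon is taken as a hypothesis \cite{VdM}.

The linear fact behind all three theorems is that the Wronskian of the
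Jost solutions cannot vanish at a frequency which propagates at one of
the two ends (see \cite[Section 3.1]{DS}). Here every nonzero frequency
propagates at the left end. To use this nonlinearly we exchange the
roles of space and time, and reconstruct the solution from the wave that
leaves through that end. This wave has finite energy, so at late times
it is nearly constant, and constant data generate static solutions.
Sideways arguments are classical for massless strings, see
\cite{Zuazua} and \cite{Komech}. We also use Kato's method of smooth
perturbations, Levine's concavity argument \cite{Levine} with a cutoff
as in \cite{DKM}, the red-shift estimate of \cite{DR}, and time
dependent versions of the no-hair arguments of \cite{Bek1}, \cite{Bek2},
\cite{Sud}.

Theorems \ref{the:step}, \ref{the:schw} and \ref{the:EKG} are proved in
Sections \ref{sec:step}, \ref{sec:schw} and \ref{sec:EKG} respectively.
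The last of these depends only on the Appendix.

\begin{remark}
Spherical symmetry is essential to the method. We obtain integrated
decay but no pointwise rate; whether the linear rate $\tau^{-5/6}$
persists for \eqref{eq:EKG} is left open. Also, Theorem \ref{the:EKG}
shows that the mass which is not absorbed leaves every bounded region,
but unlike Theorem \ref{the:schw} it does not identify this part with a
linear wave.
\end{remark}

\section{Local decay and soliton resolution for a steplike potential}
\label{sec:step}

Throughout this section we assume (V) and (N), and we write
\begin{equation*}
  G(s,u)=v(s)u+N(s,u),\qquad
  \rho(s)=\begin{cases}e^{\delta s}&\text{if $s\le0$,}\\
  \bra{s}^{-\gamma}&\text{if $s\ge0$.}\end{cases}
\end{equation*}
A function $u\in X$ belongs to $H^{1}(0,\infty)$ and satisfies
$|u(s)|\le C\|u\|_{X}\bra{\min(s,0)}^{1/2}$. In particular
$\|\rho u\|_{L^{2}}\le C\|u\|_{X}$. For $u$ in a bounded subset of $X$,
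and for each $R$, we have
\begin{equation}\label{eq:bounds}
  |\partial_{u}N(s,u)|\le C\rho^{2}\ \text{ on }\R,\qquad
  |G(s,u)|+|\partial_{u}G(s,u)|\le C_{R}e^{2\delta s}\ \text{ for }
  s\le R .
\end{equation}
Thus $N:X\to L^{2}$ is Lipschitz on bounded sets. The linear flow $S(t)$
is an isometric group on $\E$, so \eqref{eq:main} is locally well posed,
and a solution continues as long as its norm stays bounded.

Weak convergence in $X$ implies pointwise convergence. By dominated
convergence and \eqref{eq:bounds},
\begin{equation}\label{eq:compact}
  u_{n}\rightharpoonup u\ \text{in }X\quad\Longrightarrow\quad
  \|N(u_{n})-N(u)\|_{X^{*}}\le C\|\rho(u_{n}-u)\|_{L^{2}}\to0 .
\end{equation}

\subsection{The radiation field at $-\infty$}

For $t\ge0$ consider the sideways cone
\begin{equation*}
  \Gamma(t,s)=\{(t',\sigma):\ t'\ge0,\ |t'-t|\le s-\sigma\}.
\end{equation*}
Given a solution, we write $G[t,s]=G(s,u(t,s))$.

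\begin{lemma}\label{lem:rep}
Let $u$ be a solution on $[0,\infty)$. Assume that, for each $\xi\in\R$,
$|u|\le C_{\xi}\bra{s}^{1/2}$ on
$\Omega_{\xi}=\{t\ge0,\ s+t\le\xi\}$. Then there are
$h,k\in H^{1}_{loc}(\R)$, with $\|k'\|_{L^{2}}\le\|\vec u(0)\|_{\E}$,
such that
\begin{align}
  u(t,s)&=h(s+t)+k(s-t)+\frac12\iint_{\Gamma(t,s)}G,\label{eq:rep}\\
  (u_{s}+u_{t})(t,s)&=2h'(s+t)
   +\int_{-\infty}^{s}G[t+s-\sigma,\sigma]\,d\sigma,\label{eq:repL}\\
  (u_{s}-u_{t})(t,s)&=2k'(s-t)
   +\int_{s-t}^{s}G[t-s+\sigma,\sigma]\,d\sigma.\label{eq:repR}
\end{align}
If $\sup_{t}\|\vec u(t)\|_{\E}\le B$, the assumption holds and
$\|h'\|_{L^{2}(\R)}\le C_{B}$.
\end{lemma}

\begin{proof}
By d'Alembert's formula,
$u=h_{0}(s+t)+k(s-t)-\frac12\iint G$, where the integral is over the
backward characteristic triangle with vertex $(t,s)$. Up to a null set,
this triangle and $\Gamma(t,s)$ form a partition of $\Omega_{s+t}$, and
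$G$ is integrable on $\Omega_{s+t}$. Hence \eqref{eq:rep} holds with
$h(\xi)=h_{0}(\xi)-\frac12\iint_{\Omega_{\xi}}G$. Differentiation gives
\eqref{eq:repL} and \eqref{eq:repR}. In the bounded case,
\eqref{eq:repL} for $s\le0$ and \eqref{eq:bounds} show that
$\|h'\|_{L^{2}(-\infty,t)}\le C_{B}$ for every $t$.
\end{proof}

\subsection{Integrated decay of the time derivative}

From now on $L^{2}_{t}$ stands for $L^{2}(0,\infty)$.

\begin{proposition}\label{pro:ut}
If $\sup_{t\ge0}\|\vec u(t)\|_{\E}\le B$, then
\begin{equation}\label{eq:ut}
  \operatorname*{ess\,sup}_{s\le R}\|u_{t}(\cdot,s)\|_{L^{2}_{t}}
  \le C_{B,R},\qquad
  \|\rho u_{t}\|_{L^{2}_{t}L^{2}_{s}}\le C_{B}.
\end{equation}
\end{proposition}

\begin{proof}
All constants may depend on $B$. For $0\le a\le1$ let
$z=z^{a}=u(\cdot+a)-u$. This function is bounded in $\E$, and by
\eqref{eq:bounds}
\begin{equation*}
  z_{tt}-z_{ss}+vz+bz=0,\qquad |b(t,s)|\le C\rho^{2}.
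\end{equation*}
Since $u_{t}=z^{1}-\int_{0}^{1}z^{a}_{t}\,da$, it is enough to prove the
bounds \eqref{eq:ut} for $z$ and $z_{t}$, uniformly in $a$.

\emph{First region: $s\le R$.} Subtracting two copies of \eqref{eq:rep}
we get
\begin{equation*}
  z(t,s)=z_{0}(t,s)+\frac12\iint_{\Gamma(t,s)}(v+b)z .
\end{equation*}
Here $z_{0}$ consists of the increments of $h$ and $k$ over intervals of
length $a$, and of half the integral of $G$ over
$\Gamma(t+a,s)\cap\{t'<a\}$. On the last set $\sigma\le s-t$, so this
integral is $O_{R}(e^{-2\delta t})$. Since $h',k'\in L^{2}$, we have
$\|z_{0}(\cdot,s)\|_{L^{2}_{t}}\le C_{R}$.

For $0<\epsilon<\delta/2$ set
$\theta(s)=\|e^{-\epsilon t}z(\cdot,s)\|_{L^{2}_{t}}$, which is
$O_{\epsilon}(\bra{s}^{1/2})$. By Minkowski's inequality,
\begin{equation*}
  \theta(s)\le C_{R}+C_{R}\int_{-\infty}^{s}(s-\sigma)
  e^{\epsilon(s-\sigma)}e^{2\delta\sigma}\theta(\sigma)\,d\sigma
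  \le C_{R}+C_{R}'\int_{-\infty}^{s}e^{\delta\sigma}\theta(\sigma)
  \,d\sigma .
\end{equation*}
Gronwall's lemma bounds $\theta$ on $(-\infty,R]$ uniformly in
$\epsilon$, and we let $\epsilon\to0$. Taking the same differences in
\eqref{eq:repL} and \eqref{eq:repR}, we conclude that for every $R$
\begin{equation}\label{eq:local}
  \operatorname*{ess\,sup}_{s\le R}\int_{0}^{\infty}
  (z^{2}+z_{t}^{2}+z_{s}^{2})\,dt\le C_{R}.
\end{equation}

\emph{Second region: $s\ge R$.} Let $R\ge s_{0}$, and let $\chi$ be a
smooth cutoff equal to $0$ for $s\le R$ and to $1$ for $s\ge R+1$. Then
$\zeta=\chi z$ solves
\begin{equation*}
  \zeta_{tt}-\zeta_{ss}+v\zeta=f,\qquad
  f=-b\zeta-2\chi'z_{s}-\chi''z .
\end{equation*}
Let $Y=1+s^{-1/2}$ and $\mathcal{M}\zeta=Y\zeta_{s}+\frac12Y'\zeta$.
Integration by parts, justified by mollifying in time, gives
\begin{equation}\label{eq:mor}
  \frac{d}{dt}\int\zeta_{t}\,\mathcal{M}\zeta
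  =\int\Bigl(\frac12s^{-3/2}\zeta_{s}^{2}
   -\frac{15}{32}s^{-7/2}\zeta^{2}+\frac12Yv'\zeta^{2}\Bigr)
   +\int f\,\mathcal{M}\zeta .
\end{equation}
Hardy's inequality reads
$\int s^{-7/2}\zeta^{2}\le\frac{16}{25}\int s^{-3/2}\zeta_{s}^{2}$. So
the first integral on the right of \eqref{eq:mor} is at least
$\int(\frac15s^{-3/2}\zeta_{s}^{2}+\frac12v'\zeta^{2})$. In turn this is
at least $c\mathcal{B}$, where
\begin{equation*}
  \mathcal{B}=\int(s^{-3/2}\zeta_{s}^{2}+\rho^{2}\zeta^{2})\,ds
\end{equation*}
and $c>0$ does not depend on $R$. Here we use Hardy's inequality again
if $\gamma=2$, and the lower bound on $v'$ if $\gamma=1$.

Since $|b|\le C\rho^{2}$ and $\rho\le s^{-1}$, we have
$\int|b\zeta\,\mathcal{M}\zeta|\le CR^{-1/4}\mathcal{B}$. We fix $R$ so
large that this term is absorbed. The remaining terms of $f$ are
supported in $[R,R+1]$, and their contribution is integrable in time by
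\eqref{eq:local}. As $\int\zeta_{t}\,\mathcal{M}\zeta$ is bounded, we
obtain $\int_{0}^{\infty}\mathcal{B}\,dt\le C$. Finally, the identity
\begin{equation*}
  \frac{d}{dt}\int\rho^{2}\zeta\zeta_{t}
  =\int\rho^{2}(\zeta_{t}^{2}-\zeta_{s}^{2}-v\zeta^{2}+f\zeta)
   -\int(\rho^{2})'\zeta\zeta_{s}
\end{equation*}
gives $\|\rho\zeta_{t}\|_{L^{2}_{t}L^{2}_{s}}\le C$. Together with
\eqref{eq:local} this completes the proof.
\end{proof}

For linear waves we need the same estimate without the time derivative.

\begin{lemma}\label{lem:lin}
Every linear wave $\varphi$ satisfies
$\|\rho\varphi\|_{L^{2}_{t}L^{2}_{s}}\le C\|\vec\varphi(0)\|_{\E}$.
\end{lemma}

\begin{proof}
Let $\|\vec\varphi(0)\|_{\E}=1$, so that \eqref{eq:ut} holds for
$\varphi$. Let $j$ be the Jost solution at zero energy: $j''=vj$ and
$j\to1$ at $-\infty$. Then $j\ge1$, and $0\le j'\le C_{R}e^{2\delta s}$
for $s\le R$. The function $P=j(\varphi_{s}-\varphi_{t})-j'\varphi$
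solves
\begin{equation*}
  P_{t}+P_{s}=-2j'\varphi_{t},\qquad
  \|P(0,\cdot)\|_{L^{2}(-\infty,R)}\le C_{R}.
\end{equation*}
We integrate along characteristics and use \eqref{eq:ut}. Since
$j^{2}(\varphi/j)_{s}=P+j\varphi_{t}$, we get
\begin{equation}\label{eq:quot}
  \operatorname*{ess\,sup}_{s\le R}
  \|(\varphi/j)_{s}(\cdot,s)\|_{L^{2}_{t}}\le C_{R}.
\end{equation}

Let $\eta=0$ for $s\le s_{0}$, $\eta=s-s_{0}$ on $[s_{0},s_{0}+1]$, and
$\eta=(1+\epsilon(s-s_{0}-1))^{-\gamma}$ for $s\ge s_{0}+1$, where
$8\epsilon^{2}=v(s_{0})$. Multiplying the equation by $\eta^{2}\varphi$
and using \eqref{eq:ut}, we obtain for every $T$
\begin{equation*}
  \int_{0}^{T}\!\!\int\bigl(\eta^{2}\varphi_{s}^{2}
  +v\eta^{2}\varphi^{2}+2\eta\eta'\varphi\varphi_{s}\bigr)\le C .
\end{equation*}
For $s\ge s_{0}+1$ we have $|\eta'|\le2\epsilon\eta$, and the integrand
is at least $\frac12v\eta^{2}\varphi^{2}$. On $[s_{0},s_{0}+1]$ we write
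$\varphi_{s}=(j'/j)\varphi+j(\varphi/j)_{s}$. Since $j'\ge0$, the
integrand there is at least
$\frac12v\eta^{2}\varphi^{2}-C(\varphi/j)_{s}^{2}$. Hence
$\|\eta\varphi\|_{L^{2}_{t}L^{2}_{s}}\le C$. Integrating \eqref{eq:quot}
in $s$ from the interval $[s_{0}+1,s_{0}+2]$, we also get
$\|\varphi(\cdot,s)\|_{L^{2}_{t}}\le C\bra{s}$ for $s\le s_{0}+1$. The
two bounds give the claim.
\end{proof}

\subsection{Proof of Theorem \ref{the:step}}

The operator $H=-\partial_{s}^{2}+v$ is the Riesz isomorphism from $X$
to $X^{*}$. Define
\begin{equation*}
  q(t)=-H^{-1}N(u(t)),\qquad \vec\psi(t)=\vec u(t)-(q(t),0).
\end{equation*}
For any linear wave $\varphi$ we have
$(\vec\psi,\vec\varphi)_{\E}=(\vec u,\vec\varphi)_{\E}+\int N(u)\varphi$,
and the first term has time derivative $-\int N(u)\varphi_{t}$.
Therefore
\begin{equation*}
  \frac{d}{dt}(\vec\psi,\vec\varphi)_{\E}
  =\int\partial_{u}N(s,u)\,u_{t}\,\varphi\,ds .
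\end{equation*}
By \eqref{eq:bounds}, Lemma \ref{lem:lin} and duality,
\begin{equation*}
  \|S(-t_{2})\vec\psi(t_{2})-S(-t_{1})\vec\psi(t_{1})\|_{\E}
  \le C\|\rho u_{t}\|_{L^{2}([t_{1},t_{2}]\times\R)} .
\end{equation*}
By Proposition \ref{pro:ut}, $S(-t)\vec\psi(t)$ converges in $\E$. That
is, $\vec\psi-\vec u_{+}\to0$ for some linear wave $u_{+}$.

By \eqref{eq:compact}, the continuous curve $q(t)$ is precompact in $X$.
Its limit points as $t\to\infty$ therefore form a compact connected set
$\mathcal{K}$, whose distance from $q(t)$ tends to zero. Let
$t_{n}\to\infty$, and pass to a subsequence such that
$u(t_{n})\rightharpoonup Q$ in $X$. By \eqref{eq:ut},
$\rho u(t_{n}+t)\to\rho Q$ in $L^{2}$, uniformly for $0\le t\le1$.
Passing to the limit in \eqref{eq:main} we see that $Q$ is a static
solution, and \eqref{eq:compact} gives
$q(t_{n})\to-H^{-1}N(Q)=Q$. Hence $\mathcal{K}$ consists of static
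solutions. \qed

\section{The Schwarzschild background}\label{sec:schw}

We now take $v$ and $N$ as in \eqref{eq:vN}, with $p\ge3$. Assumptions
(V) and (N) hold with $3\delta=1/(2M)$, $\gamma=1$ and $\ell=p-1$. The
energy
\begin{equation*}
  E=\frac12\|\vec u\|_{\E}^{2}+\frac{\mu}{p+1}\int w|u|^{p+1}ds
\end{equation*}
is conserved, and a static solution satisfies
\begin{equation}\label{eq:nehari}
  \|Q\|_{X}^{2}=-\mu\int w|Q|^{p+1}ds .
\end{equation}
For $\mu=1$ all solutions are therefore global and bounded, the only
static solution is $0$, and Theorem \ref{the:step} applies. For the rest
of the section let $\mu=-1$. Theorem \ref{the:schw} follows from Theorem
\ref{the:step} and Propositions \ref{pro:bdd} and \ref{pro:finite}
below.

For $c\in\R$ we denote by $Q_{c}$ the unique solution, bounded near
$-\infty$, of
\begin{equation}\label{eq:Qc}
  Q_{c}(s)=c+\int_{-\infty}^{s}(s-\sigma)G(\sigma,Q_{c}(\sigma))
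  \,d\sigma ,
\end{equation}
on its maximal interval $(-\infty,s_{c})$. A static solution has
$Q'\in L^{2}$ and $Q''=O(e^{2\delta s})$ at $-\infty$, so it equals
$Q_{c}$ with $c=Q(-\infty)$.

\subsection{Global solutions are bounded}

\begin{proposition}\label{pro:bdd}
A solution defined on $[0,\infty)$ is bounded in $\E$.
\end{proposition}

\begin{proof}
\emph{Step 1: a bound near the horizon.} For each $B$ there are
$R_{B},C_{B}$ such that, for any $T\ge0$,
\begin{equation}\label{eq:wedge}
  \|\vec u(T)\|_{\E}\le B\quad\Longrightarrow\quad
  |u|\le C_{B}\bra{s}^{1/2}\ \text{ on }\Gamma(T,-R_{B}).
\end{equation}
To see this, apply d'Alembert's formula from time $T$, forward or
backward, at a point of $\Gamma(T,-R)$ with $R>0$. Since
$|t-T|\le|s|$, the free part is at most $CB\bra{s}^{1/2}$. The
characteristic triangle is contained in $\Gamma(T,-R)$, and the integral
of $e^{3\delta\sigma}\bra{\sigma}^{p/2}$ over $\Gamma(T,-R)$ tends to
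zero as $R\to\infty$, uniformly in $T$. A continuity argument on the
triangle gives \eqref{eq:wedge}.

\emph{Step 2: the norm does not tend to infinity.} Suppose that it does.
By \eqref{eq:wedge} with $T=0$, for large $t$ we have
$|u|\le C\bra{s}^{1/2}$ on $s\le-2t$. Integrating along characteristics
from $t=0$, we see that $u_{t}$ and $u_{s}$ are bounded in
$L^{2}(-\infty,-2t)$.

Let $\chi=\chi(s/t)$ be a smooth cutoff with values in $[0,1]$, equal to
$0$ for $s\le-3t$ and to $1$ for $s\ge-2t$. Set $I=\int\chi u^{2}$ and
$J=\int\chi uu_{t}$. Then $I'=2J+O(t)$, and by conservation of energy
\begin{equation*}
  J'=\frac{p+3}{2}\|u_{t}\|_{L^{2}}^{2}+\frac{p-1}{2}\|u\|_{X}^{2}+O(1)
  \ge\frac52\|u_{t}\|_{L^{2}}^{2}+\frac12\|\vec u\|_{\E}^{2}-C .
\end{equation*}
Hence $J/t\to\infty$ and $I'=(2+o(1))J$. For large $t$ it follows that
$J'\ge\frac52J^{2}/I\ge\frac65JI'/I$. Thus $J\ge cI^{6/5}$ and
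$I'\ge cI^{6/5}$, which is impossible on a half line.

\emph{Step 3: bounded sequences have static limits.} Let
$t_{n}\to\infty$ with $\|\vec u(t_{n})\|_{\E}\le B$. Given $\xi$, for
large $n$ the set $\Omega_{\xi}$ is contained in
$\{t\le t_{n}\}\cup\Gamma(t_{n},-R_{B})$. So Lemma \ref{lem:rep}
applies. From \eqref{eq:repL} at time $t_{n}$ and \eqref{eq:wedge} we
get $\|h'\|_{L^{2}(-\infty,t_{n}-R_{B})}\le C_{B}$, hence
$h'\in L^{2}(\R)$. Formula \eqref{eq:rep} at $(t_{n},-R_{B})$ then shows
that $h(t_{n})+k(-t_{n})$ is bounded. Passing to a subsequence, we
assume that it tends to some $c$.

Fix $R<s_{c}$. For $s\le R$ let $d_{n}(s)$ be the supremum of
$|u(t,s)-Q_{c}(s)|$ over those $t$ for which
$(t,s)\in\Gamma(t_{n},R)$. Subtracting \eqref{eq:Qc} from \eqref{eq:rep}
we obtain $d_{n}\le\epsilon_{n}+D_{n}$, with
\begin{equation*}
  D_{n}(s)=C\int_{-\infty}^{s}(R-\sigma)e^{3\delta\sigma}
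  (1+d_{n})^{p-1}d_{n}\,d\sigma<\infty .
\end{equation*}
The function $\epsilon_{n}(s)$ accounts for $h(s+t)+k(s-t)-c$ and for
the part $t'<0$ of the cone, which is missing from $\Gamma(t,s)$. Since
$h',k'\in L^{2}$, we have $\epsilon_{n}(s)\le C\bra{s}^{1/2}$ and
$\epsilon_{n}(s)\to0$ for each $s$. As long as $D_{n}\le1$,
\begin{equation*}
  D_{n}'\le Ce^{2\delta s}(\epsilon_{n}+D_{n}),\qquad D_{n}(-\infty)=0.
\end{equation*}
By Gronwall's lemma and dominated convergence, $D_{n}(R)\to0$. Therefore
$u(t_{n},s)\to Q_{c}(s)$ for all $s<s_{c}$. The functions $u(t_{n})$ are
bounded in $X$, so $Q_{c}$ cannot blow up. Thus $s_{c}=\infty$, $Q_{c}$
is a static solution, and $u(t_{n})\rightharpoonup Q_{c}$ in $X$.

\emph{Conclusion.} Along this subsequence, \eqref{eq:compact} and
\eqref{eq:nehari} give
\begin{equation*}
  E=\frac12\|\vec u(t_{n})\|_{\E}^{2}-\frac{\|Q_{c}\|_{X}^{2}}{p+1}+o(1)
  \ge\Bigl(\frac12-\frac1{p+1}\Bigr)\|\vec u(t_{n})\|_{\E}^{2}+o(1).
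\end{equation*}
So the finite limit points of $\|\vec u(t)\|_{\E}$ as $t\to\infty$ form
a bounded set, which is nonempty by Step 2. Since the norm is continuous
in $t$, it is bounded.
\end{proof}

\subsection{Static solutions are isolated}

\begin{proposition}\label{pro:finite}
Each ball of $X$ contains finitely many static solutions.
\end{proposition}

\begin{proof}
By \eqref{eq:compact} and $Q=-H^{-1}N(Q)$, the static solutions of norm
at most $B$ form a compact subset of $X$. The map $Q\mapsto Q(-\infty)$
is continuous and injective on it, by \eqref{eq:Qc}. Let
$\mathcal{C}\subset\R$ be its compact image. We show that every
accumulation point $c_{*}$ of $\mathcal{C}$ is interior to
$\mathcal{C}$. The set of accumulation points is then open and compact,
hence empty.

By \eqref{eq:nehari} we have $\|Q\|_{X}^{2}\le C\|Q\|_{X}^{p+1}$, so $0$
is isolated and $c_{*}\neq0$. Put $Q_{*}=Q_{c_{*}}$. Choose $R$ so large
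that $v-pw|u|^{p-1}\ge m^{2}/2$ on $[R,\infty)$ whenever
$\|u\|_{X}\le2B$. By the maximum principle, $Q_{*}$ has no zero on
$[R,\infty)$, and $|Q_{*}|$ decreases exponentially there.

We look for solutions on $[R,\infty)$ of the form $Q_{*}(1+\eta)$, with
$\eta$ small and bounded. They are obtained from
\begin{equation*}
  \eta(s)=\alpha-\int_{s}^{\infty}Q_{*}(s')^{-2}\int_{s'}^{\infty}
  w|Q_{*}|^{p+1}\bigl((1+\eta)^{p}-1-\eta\bigr)\,d\sigma\,ds' .
\end{equation*}
After increasing $R$, the right side is a contraction with small
constant for small complex $\alpha$ and $\eta$. So $\eta$ is analytic in
$\alpha$, and $\partial_{\alpha}\eta(R)\neq0$. The data at $R$ of these
decaying solutions thus lie on a graph $Q'(R)=\mathcal{G}(Q(R))$, with
$\mathcal{G}$ real analytic near $Q_{*}(R)$. Again by the maximum
principle, for $c\in\mathcal{C}$ near $c_{*}$ the function $Q_{c}$
coincides on $[R,\infty)$ with the member of this family that has the
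same value at $R$.

The map $c\mapsto(Q_{c}(R),Q_{c}'(R))$ is also real analytic near
$c_{*}$. Indeed, the nonlinearity is analytic where $Q_{*}\neq0$, and in
particular near $-\infty$. The zeros of $Q_{*}$ are simple and finite in
number. Across each of them we use $Q$ as the independent variable:
\begin{equation*}
  \frac{ds}{dQ}=\frac1P,\qquad
  \frac{dP}{dQ}=\frac{v(s)Q-w(s)|Q|^{p-1}Q}{P},\qquad P=Q'.
\end{equation*}
This system is continuous in $Q$ and analytic in $(s,P)$, so its flow is
analytic in the initial data.

The analytic function $Q_{c}'(R)-\mathcal{G}(Q_{c}(R))$ vanishes on
$\mathcal{C}$ near $c_{*}$, hence identically. So $c\mapsto Q_{c}$ is,
near $c_{*}$, a $C^{1}$ curve of static solutions in $X$. These are
critical points of the energy, which is therefore constant on the curve.
By \eqref{eq:nehari} the norm is constant as well, and $c_{*}$ is
interior to $\mathcal{C}$.
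\end{proof}

\section{Self-gravitating fields}\label{sec:EKG}

We turn to Theorem \ref{the:EKG}. In null coordinates \eqref{eq:EKG}
consists of the wave equations
\begin{align}
  (rr_{x})_{y}&=e^{\omega}(1-2r^{2}U),\label{eq:r}\\
  r\phi_{xy}+r_{x}\phi_{y}+r_{y}\phi_{x}&=re^{\omega}\nabla U,
  \label{eq:phi}\\
  \omega_{xy}&=-2\phi_{x}\cdot\phi_{y}-2r^{-2}(e^{\omega}-r_{x}r_{y}),
  \label{eq:om}
\end{align}
and of the Raychaudhuri equations
\begin{equation}\label{eq:ray}
  (e^{-\omega}r_{x})_{x}=-re^{-\omega}|\phi_{x}|^{2},\qquad
  (e^{-\omega}r_{y})_{y}=-re^{-\omega}|\phi_{y}|^{2}.
\end{equation}
Equations \eqref{eq:r}--\eqref{eq:om} form a system for
$\Phi=(r,\phi,\omega)$ of the type \eqref{eq:sys} studied in the
Appendix. It is invariant under the boosts
$(x,y)\mapsto(x/\Lambda,\Lambda y)$, which replace the time translations
of the previous sections. We reparametrize $y$ so that $\omega=0$ on
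$\Hor$.

\subsection{The horizon}

On $\Hor$ we have $r_{yy}=-r|\phi_{y}|^{2}$ and $r_{y}\ge0$, so
$\int_{\Hor}|\phi_{y}|^{2}dy<\infty$. Suppose that $y_{*}<\infty$. Then
$\Phi(0,y)$ stays in a compact set and the assumptions of Lemma
\ref{lem:apriori} hold. The lemma bounds $r$ on the entire ray
$x=\epsilon_{0}/y_{*}$, contrary to (E2). Hence $y_{*}=\infty$. Since
$y$ is an affine parameter, $\Hor$ is complete.

The function $r(0,y)$ is concave and increases to $2M$. Therefore
\begin{equation}\label{eq:flux}
  yr_{y}(0,y)\to0,\qquad
  \int_{\Hor}y\,(r_{y}^{2}+|\phi_{y}|^{2})\,dy<\infty .
\end{equation}
Next, \eqref{eq:r} and (E1) give
\begin{equation}\label{eq:rx}
  0<rr_{x}(0,y)=rr_{x}(0,1)+\int_{1}^{y}(1-2r^{2}U)(0,y')\,dy' .
\end{equation}
Thus every interval $[y,2y]$ contains a point where $U(\phi)\le C$. The
oscillation of $\phi$ on such intervals is bounded, by \eqref{eq:flux}.
It follows from \eqref{eq:U} that $\phi$ is bounded on $\Hor$, and both
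lemmas of the Appendix apply.

In \eqref{eq:EF} we have $d\tau=2\,dy/r_{x}(0,y)$. By \eqref{eq:rx},
$r_{x}(0,y)\le Cy$. Hence $\tau\to\infty$ as $y\to\infty$, and by
\eqref{eq:flux}
\begin{equation}\label{eq:massH}
  F=r_{x}r_{y}\to0,\qquad \varpi\to M\qquad\text{along }\Hor .
\end{equation}

\subsection{Static limits}

Take any sequence $\Lambda_{n}\to\infty$ such that
$\phi(0,\Lambda_{n})$ converges, say to $c$. By Lemma \ref{lem:limit},
\begin{equation}\label{eq:conv}
  \Phi(z/\Lambda_{n},\Lambda_{n})\to\Psi(z)\quad
  \text{in }C^{1}_{loc}([0,Z)),
\end{equation}
where $\Psi(xy)$ is the maximal boost invariant solution with
$\Psi(0)=(2M,c,0)$. In this subsection $(r,\phi,\omega)$ denote the
components of $\Psi$. They satisfy
\begin{align}
  (zrr')'&=e^{\omega}(1-2r^{2}U),\label{eq:s1}\\
  (zr^{2}\phi')'&=e^{\omega}r^{2}\nabla U,\label{eq:s2}\\
  (z\omega')'&=-2z|\phi'|^{2}-2r^{-2}(e^{\omega}-zr'^{2}).\label{eq:s3}
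\end{align}
Passing to the limit in (E1), and in the first equation of
\eqref{eq:ray} written in integral form, we also have
\begin{equation}\label{eq:s4}
  r'\ge0,\qquad (e^{-\omega}r')'=-re^{-\omega}|\phi'|^{2}.
\end{equation}
The limit is not known to be asymptotically flat, so we need a no-hair
statement without conditions at infinity.

\begin{lemma}\label{lem:nohair}
We have $Z=\infty$ and $c=0$, and $\Psi$ is the Schwarzschild solution
of mass $M$.
\end{lemma}

\begin{proof}
Let $\lambda(z)=\int_{0}^{z}e^{\omega}$. By \eqref{eq:s4}, $r$ is a
concave nondecreasing function of $\lambda$, and
\begin{equation}\label{eq:s5}
  r'\le Ce^{\omega},\qquad
  \int_{0}^{Z}e^{-\omega}|\phi'|^{2}dz<\infty .
\end{equation}
Concavity gives $\lambda e^{-\omega}r'\le r$, and \eqref{eq:s1} gives
$zrr'\le\lambda$. Hence $zr'^{2}\le e^{\omega}$, and \eqref{eq:s3}
implies $\omega\le0$.

If $Z<\infty$, then $r$, $r'$ and $\phi$ are bounded by \eqref{eq:s5}.
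By \eqref{eq:s2} and \eqref{eq:s3} so are $\phi'$, $\omega'$ and
$\omega$, which contradicts maximality. Thus $Z=\infty$.

Suppose that $c\neq0$. By \eqref{eq:s2} and \eqref{eq:U},
\begin{equation*}
  (zr^{2}\phi\cdot\phi')'=zr^{2}|\phi'|^{2}
  +e^{\omega}r^{2}\phi\cdot\nabla U\ge0,
\end{equation*}
with strict inequality near $z=0$. So $|\phi|\ge|c|$, $U(\phi)$ has a
positive lower bound, and $(|\phi|^{2})'\ge c_{1}/(zr^{2})$ for
$z\ge1$, with $c_{1}>0$. Consequently $r\to\infty$ or
$|\phi|\to\infty$. In both cases $r^{2}U\to\infty$, and \eqref{eq:s1}
gives $(zrr')'\le-e^{\omega}$ for large $z$. Since $r'\ge0$, this forces
$\int_{0}^{\infty}e^{\omega}<\infty$. But then \eqref{eq:s5} and the
Cauchy--Schwarz inequality show that $r$ and $\phi$ are both bounded, a
contradiction.

Hence $c=0$, and $\phi\equiv0$ by uniqueness. Now \eqref{eq:s1} and
\eqref{eq:s4} give $e^{\omega}=2Mr'$ and $zrr'=2M(r-2M)$. This is the
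Schwarzschild metric in Kruskal coordinates. In particular $r'>0$, and
$r\to\infty$ as $z\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{the:EKG} (i)}

By Lemma \ref{lem:nohair}, \eqref{eq:conv} holds for every sequence
$\Lambda_{n}\to\infty$, with the Schwarzschild solution as limit. Since
$\phi_{r}=\phi_{x}/r_{x}$, for every $R$ we obtain
\begin{equation}\label{eq:locconv}
  \sup_{r\le R}\,(|\phi|+|\phi_{r}|)\to0\qquad\text{as }\tau\to\infty .
\end{equation}
In the coordinates \eqref{eq:EF} the Einstein equations read
\begin{equation}\label{eq:EFeq}
  \beta_{r}=r\beta|\phi_{r}|^{2},\quad
  \varpi_{r}=\frac{r^{2}}{2}F|\phi_{r}|^{2}+r^{2}U,\quad
  \varpi_{\tau}=r^{2}\phi_{\tau}\cdot(\beta^{-1}\phi_{\tau}+F\phi_{r}).
\end{equation}
We integrate the first two from the horizon. By \eqref{eq:massH} and
\eqref{eq:locconv}, $\beta\to1$ and $\varpi\to M$ uniformly for
$r\le R$.

For large $\tau$ we have $0\le\varpi\le M_{\infty}$. Let
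$R\ge4M_{\infty}$. Then $F\ge1/2$ for $r\ge R$, so that
$\int_{r\ge R}r^{2}|\phi_{r}|^{2}dr\le4M_{\infty}$ on each ingoing ray.
Hence, for $r\ge R$,
\begin{equation*}
  |\phi(\tau,r)-\phi(\tau,R)|^{2}
  +\log\frac{\beta(\tau,r)}{\beta(\tau,R)}
  +\frac{|\varpi-M|}{r}\le\frac{9M_{\infty}}{R}.
\end{equation*}
Since $R$ is arbitrarily large, (i) follows. \qed

\subsection{Proof of Theorem \ref{the:EKG} (ii)}

Let $\lambda=\frac12\beta F$, and let
$D=\partial_{\tau}+\lambda\partial_{r}$ be the derivative along outgoing
rays. From \eqref{eq:EFeq} we get
\begin{equation}\label{eq:Dm}
  \lambda_{r}=\beta\Bigl(\frac{\varpi}{r^{2}}-rU\Bigr),\qquad
  D\varpi=r^{2}\bigl(\beta^{-1}|D\phi|^{2}+\lambda U\bigr).
\end{equation}
In particular $\int_{\Hor}|D\phi|^{2}d\tau<\infty$. The wave equation
can be written in either of the forms
\begin{align}
  \partial_{r}(rD\phi)&=-\lambda\phi_{r}+\tfrac12r\beta\nabla U,
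  \label{eq:w1}\\
  (D+\lambda_{r})(r\phi_{r})&=-D\phi+\tfrac12r\beta\nabla U.
  \label{eq:w2}
\end{align}

Let $r_{1}=2M+\epsilon$, where $\epsilon\in(0,M)$ will be chosen small.
We work on $\tau_{0}\le\tau\le T$, with $\tau_{0}=\tau_{0}(\epsilon)$
large. Below, $c$ and $C$ are positive constants independent of
$\epsilon$ and $T$, while $C_{\epsilon}$ is independent of $T$. By (i)
and the assumption on $\nabla^{2}U(0)$, we can arrange that
\begin{itemize}
\item $\frac12\le\beta\le2$, $U\ge c|\phi|^{2}$ and
$|\nabla U|\le C|\phi|$ everywhere;
\item $r\ge2M-\epsilon$ on $\Hor$, and $\lambda_{r}\ge c$ for
$r\le r_{1}$;
\item $F\ge c\epsilon$ for $r\ge r_{1}$, and $r>r_{1}$ on the outer ray
$x=x_{0}$.
\end{itemize}

\subsubsection{First region: $r\ge r_{1}$}

Set $\Pi=\beta^{-1}\phi_{\tau}$, $\Xi=\Pi+F\phi_{r}$, and
\begin{equation*}
  \mathcal{P}=\beta\Bigl(\frac{|\Pi|^{2}+|\Xi|^{2}}{2F}-U\Bigr)
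  =\frac{|D\phi|^{2}}{\beta F}+\frac{\beta F}{4}|\phi_{r}|^{2}-\beta U.
\end{equation*}
We claim the exact identity
\begin{equation}\label{eq:press}
  \partial_{\tau}\Bigl(\frac{|\phi_{r}|^{2}}{2}-\frac UF\Bigr)
  +\partial_{r}\mathcal{P}=-\mathcal{Q},\qquad
  \mathcal{Q}=\frac{2\beta|\Xi|^{2}}{rF}
  +\frac{\beta\varpi}{r^{2}F^{2}}\bigl(|\Pi|^{2}+|\Xi|^{2}\bigr).
\end{equation}
Indeed, \eqref{eq:w1} is equivalent to
$2\phi_{\tau r}+\beta F\phi_{rr}-\beta\nabla U
=-2\lambda_{r}\phi_{r}-2\beta\Xi/r$. Expanding the left side of
\eqref{eq:press} and substituting, we find
\begin{equation*}
  -\frac{2\beta|\Xi|^{2}}{rF}
  -\lambda_{r}\frac{|\Pi|^{2}+|\Xi|^{2}}{F^{2}}
  +\frac{UF_{\tau}}{F^{2}}-\beta_{r}U .
\end{equation*}
By \eqref{eq:EFeq}, $F_{\tau}=-2r\beta\,\Pi\cdot\Xi$. Inserting also
$\lambda_{r}$ and $\beta_{r}$, the terms containing $U$ add up to
$r\beta UF^{-2}(|\Pi-\Xi|^{2}-F^{2}|\phi_{r}|^{2})=0$. This proves
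\eqref{eq:press}.

We integrate \eqref{eq:press} over the part of $\mathcal{D}$ where
$r\ge r_{1}$ and $\tau_{0}\le\tau\le T$. On the two ingoing rays, the
modulus of the boundary integrand is at most $\varpi_{r}/(r^{2}F)$. On
the outer ray the integrand is $|D\phi|^{2}/(\beta F)-\frac12\beta U$,
whose modulus is at most $D\varpi/(r^{2}F)$. Since $\varpi$ is bounded,
\begin{equation}\label{eq:far}
  \iint\mathcal{Q}\,dr\,d\tau\le C_{\epsilon}
  +\int_{r=r_{1}}\mathcal{P}\,d\tau .
\end{equation}

\subsubsection{Second region: $r\le r_{1}$}

Let $\phi_{\Hor}(\tau)$ be the value of $\phi$ on the horizon. With all
integrals taken over $\tau_{0}\le\tau\le T$, put
\begin{gather*}
  I_{0}=\int|\phi_{\Hor}|^{2}d\tau,\qquad
  I_{1}=\int\sup_{r\le r_{1}}
  \bigl(|D\phi|^{2}+|\phi-\phi_{\Hor}|^{2}\bigr)d\tau,\\
  I_{2}=\iint_{r\le r_{1}}|\phi_{r}|^{2}dr\,d\tau
  +\int_{r=r_{1}}F|\phi_{r}|^{2}d\tau .
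\end{gather*}
The region has width at most $2\epsilon$. Integrating $\phi_{r}$ and
\eqref{eq:w1} from the horizon gives
\begin{equation*}
  I_{1}\le C_{\epsilon}+C\epsilon I_{2}+C\epsilon^{2}I_{0}.
\end{equation*}
On the other hand, by \eqref{eq:w2},
\begin{equation*}
  \partial_{\tau}|r\phi_{r}|^{2}+\partial_{r}(\lambda|r\phi_{r}|^{2})
  +\lambda_{r}|r\phi_{r}|^{2}
  =r\phi_{r}\cdot(r\beta\nabla U-2D\phi).
\end{equation*}
There is no flux through $\Hor$, which is an integral curve of $D$.
Since $\lambda_{r}\ge c$, we get
$I_{2}\le C_{\epsilon}+C\epsilon(I_{0}+I_{1})$. For small $\epsilon$ the
two inequalities yield
\begin{equation}\label{eq:near}
  I_{1}\le C_{\epsilon}+C\epsilon^{2}I_{0},\qquad
  I_{2}\le C_{\epsilon}+C\epsilon I_{0}.
\end{equation}

On $r=r_{1}$ we have $F\ge c\epsilon$ and
$U\ge c|\phi_{\Hor}|^{2}-C|\phi-\phi_{\Hor}|^{2}$. Therefore
\begin{equation*}
  \int_{r=r_{1}}\mathcal{P}\,d\tau\le\frac{C}{\epsilon}I_{1}+CI_{2}-cI_{0}
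  \le C_{\epsilon}-(c-C\epsilon)I_{0}.
\end{equation*}
We fix $\epsilon$ with $C\epsilon<c$. By \eqref{eq:far} and
\eqref{eq:near}, the quantities $\iint\mathcal{Q}$, $I_{0}$, $I_{1}$ and
$I_{2}$ are bounded uniformly in $T$. Hence $\int_{\Hor}|\phi|^{2}d\tau$
and $\iint r^{-2}(|\phi_{\tau}|^{2}+|\phi_{r}|^{2})\,dr\,d\tau$ are
finite. Hardy's inequality on the ingoing rays,
\begin{equation*}
  \int r^{-4}|\phi|^{2}dr\le C|\phi_{\Hor}|^{2}
  +C\int r^{-2}|\phi_{r}|^{2}dr,
\end{equation*}
completes the proof. \qed

\appendix
\section{Two lemmas on systems with null forms}\label{sec:app}

We consider $C^{2}$ solutions of
\begin{equation}\label{eq:sys}
  \Phi_{xy}=A(\Phi)[\Phi_{x},\Phi_{y}]+B(\Phi)\qquad
  \text{on }[0,x_{0}]\times[1,y_{*}),
\end{equation}
with values in an open set $\mathcal{O}\subset\R^{n}$. Here $A$ and $B$
are smooth on $\mathcal{O}$, and $A(\Phi)$ is bilinear. We assume that
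$\Phi(0,y)$ stays in a compact set $K\subset\mathcal{O}$, and that
\begin{equation}\label{eq:I}
  I=\int_{1}^{y_{*}}y\,|\Phi_{y}(0,y)|^{2}dy<\infty .
\end{equation}
Note that $\Phi(0,\cdot)$ may have infinite variation.

\begin{lemma}\label{lem:apriori}
There are $\epsilon_{0}\in(0,x_{0}]$ and $C_{0}$ such that, in the
region $xy\le\epsilon_{0}$, the function $\Phi$ stays in a compact
subset of $\mathcal{O}$ and $|\Phi_{x}|\le C_{0}y$.
\end{lemma}

\begin{proof}
Let $K'\subset\mathcal{O}$ be a compact neighbourhood of $K$, and let
$a>0$ bound $|A|$ and $|B|$ on $K'$. Define
\begin{equation*}
  C_{1}=2a^{2}(I+1),\qquad
  C_{0}=e^{C_{1}}\Bigl(\sup_{x}|\Phi_{x}(x,1)|+2a\Bigr).
\end{equation*}
We argue by continuity in $y$, assuming $|\Phi_{x}|\le2C_{0}y$. If
$\epsilon_{0}\le1$ is small enough, this implies $\Phi\in K'$ and
$a\int_{0}^{x}|\Phi_{x}|\,dx'\le\log2$. Gronwall's lemma in $x$ then
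gives $|\Phi_{y}(x,y)|\le2|\Phi_{y}(0,y)|+2ax$. Hence, for
$1\le y'\le y$,
\begin{equation*}
  a\int_{y'}^{y}|\Phi_{y}(x,\cdot)|
  \le2a\Bigl(I\log\frac{y}{y'}\Bigr)^{1/2}+2a^{2}
  \le\frac12\log\frac{y}{y'}+C_{1}.
\end{equation*}
Gronwall's lemma in $y$ now gives
\begin{equation*}
  |\Phi_{x}(x,y)|\le e^{C_{1}}\Bigl(y^{1/2}|\Phi_{x}(x,1)|
  +a\int_{1}^{y}(y/y')^{1/2}dy'\Bigr)\le C_{0}y,
\end{equation*}
which closes the argument.
\end{proof}

A function $\Psi(xy)$, with $\Psi$ of class $C^{1}$, solves
\eqref{eq:sys} if and only if
\begin{equation*}
  \Psi'(z)=\frac1z\int_{0}^{z}
  \bigl(z'A(\Psi)[\Psi',\Psi']+B(\Psi)\bigr)\,dz' .
\end{equation*}
For a given $\Psi(0)\in\mathcal{O}$ this equation has a unique local
solution, by contraction in $C^{1}$. We denote its maximal interval by
$[0,Z)$.

\begin{lemma}\label{lem:limit}
Let $y_{*}=\infty$, $\Lambda_{n}\to\infty$ and
$\Phi(0,\Lambda_{n})\to\Psi(0)$. Then
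$\Phi(\cdot/\Lambda_{n},\Lambda_{n})\to\Psi$ in $C^{1}([0,L])$ for every
$0<L<Z$.
\end{lemma}

\begin{proof}
Let $0<\epsilon<\min(1,\epsilon_{0}/L)$. For large $n$, the function
$\Phi_{n}(x,y)=\Phi(x/\Lambda_{n},\Lambda_{n}y)$ solves \eqref{eq:sys}
on $[0,L]\times[\epsilon,1]$. Put $\Delta=\Phi_{n}-\Psi(xy)$,
$\theta(y)=\sup_{x}|\Delta_{x}(x,y)|$, and
\begin{equation*}
  \eta_{n}=\theta(\epsilon)+\sup_{y}|\Delta(0,y)|
  +\int_{\epsilon}^{1}|\Delta_{y}(0,y)|\,dy .
\end{equation*}
The constants below do not depend on $n$ or $\epsilon$. Lemma
\ref{lem:apriori} gives $\theta(\epsilon)\le C\epsilon$. The other two
terms of $\eta_{n}$ tend to zero as $n\to\infty$, by \eqref{eq:I} and
the Cauchy--Schwarz inequality. Thus $\limsup\eta_{n}\le C\epsilon$.

We have $|\Delta|\le\eta_{n}+L\theta(y)$. As long as $\eta_{n}$ and
$\theta$ are below a fixed small constant, \eqref{eq:sys} implies
$|\Delta_{xy}|\le C(|\Delta|+|\Delta_{x}|+|\Delta_{y}|)$. Gronwall's
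lemma in $x$ gives
\begin{equation*}
  |\Delta_{y}(x,y)|\le
  C\bigl(|\Delta_{y}(0,y)|+\eta_{n}+\theta(y)\bigr).
\end{equation*}
Integrating the bound for $\Delta_{xy}$ in $y$, we find
$\theta(y)\le C\eta_{n}+C\int_{\epsilon}^{y}\theta$. By Gronwall's lemma
and continuity, $\theta\le C\eta_{n}$ on $[\epsilon,1]$ when $\eta_{n}$
is small. Therefore
$\limsup\|\Delta(\cdot,1)\|_{C^{1}([0,L])}\le C\epsilon$, and we let
$\epsilon\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} A.~Ambrosetti and P.~H. Rabinowitz.
Dual variational methods in critical point theory and applications.
\emph{J. Funct. Anal.} 14 (1973).

\bibitem{Bachelot} A.~Bachelot.
Asymptotic completeness for the Klein--Gordon equation on the
Schwarzschild metric.
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 61 (1994).

\bibitem{Bek1} J.~D. Bekenstein.
Nonexistence of baryon number for static black holes.
\emph{Phys. Rev. D} 5 (1972).

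\bibitem{Bek2} J.~D. Bekenstein.
Novel ``no-scalar-hair'' theorem for black holes.
\emph{Phys. Rev. D} 51 (1995).

\bibitem{BRS} N.~Burq, G.~Raugel and W.~Schlag.
Long time dynamics for damped Klein--Gordon equations.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem{Chr} D.~Christodoulou.
A mathematical theory of gravitational collapse.
\emph{Comm. Math. Phys.} 109 (1987).

\bibitem{Daf1} M.~Dafermos.
Spherically symmetric spacetimes with a trapped surface.
\emph{Classical Quantum Gravity} 22 (2005).

\bibitem{Daf2} M.~Dafermos.
On naked singularities and the collapse of self-gravitating Higgs
fields. \emph{Adv. Theor. Math. Phys.} 9 (2005).

\bibitem{DR} M.~Dafermos and I.~Rodnianski.
A proof of Price's law for the collapse of a self-gravitating scalar
field. \emph{Invent. Math.} 162 (2005).

\bibitem{DS} P.~D'Ancona and S.~Selberg.
Dispersive estimate for the 1D Schr\"odinger equation with a steplike
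potential. arXiv:1010.3433.

\bibitem{DKM} T.~Duyckaerts, C.~Kenig and F.~Merle.
Classification of radial solutions of the focusing, energy-critical wave
equation. \emph{Camb. J. Math.} 1 (2013).

\bibitem{HS} G.~Holzegel and J.~Smulevici.
Stability of Schwarzschild--AdS for the spherically symmetric
Einstein--Klein--Gordon system. \emph{Comm. Math. Phys.} 317 (2013).

\bibitem{Jendrej} J.~Jendrej.
Recent progress on the problem of soliton resolution.
\emph{Eur. Math. Soc. Mag.},
\url{https://euromathsoc.org/magazine/articles/237}.

\bibitem{JL} J.~Jendrej and A.~Lawrie.
Soliton resolution for the energy-critical nonlinear wave equation in
the radial case. \emph{Ann. PDE} 9 (2023).

\bibitem{Komech} A.~I. Komech.
On transitions to stationary states in one-dimensional nonlinear wave
equations. \emph{Arch. Ration. Mech. Anal.} 149 (1999).

\bibitem{KK} A.~I. Komech and A.~A. Komech.
Global attractor for a nonlinear oscillator coupled to the Klein--Gordon
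field. \emph{Arch. Ration. Mech. Anal.} 185 (2007).

\bibitem{Kom} J.~Kommemi.
The global structure of spherically symmetric charged scalar field
spacetimes. \emph{Comm. Math. Phys.} 323 (2013).

\bibitem{Levine} H.~A. Levine.
Instability and nonexistence of global solutions to nonlinear wave
equations of the form $Pu_{tt}=-Au+\mathcal{F}(u)$.
\emph{Trans. Amer. Math. Soc.} 192 (1974).

\bibitem{LiuSoffer} B.~Liu and A.~Soffer.
The large time asymptotics of nonlinear multichannel Schr\"odinger
equations. arXiv:2501.07732.

\bibitem{NS} K.~Nakanishi and W.~Schlag.
Global dynamics above the ground state energy for the focusing nonlinear
Klein--Gordon equation. \emph{J. Differential Equations} 250 (2011).

\bibitem{Nicolas} J.-P. Nicolas.
Nonlinear Klein--Gordon equation on Schwarzschild-like metrics.
\emph{J. Math. Pures Appl.} 74 (1995).

\bibitem{PSV} F.~Pasqualotto, Y.~Shlapentokh-Rothman and
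M.~Van de Moortel.
The asymptotics of massive fields on stationary spherically symmetric
black holes for all angular momenta. arXiv:2303.17767.

\bibitem{SV} Y.~Shlapentokh-Rothman and M.~Van de Moortel.
Polynomial time decay for solutions of the Klein--Gordon equation on a
subextremal Reissner--Nordstr\"om black hole. arXiv:2401.00048.

\bibitem{Sud} D.~Sudarsky.
A simple proof of a no-hair theorem in Einstein--Higgs theory.
\emph{Classical Quantum Gravity} 12 (1995).

\bibitem{Tao} T.~Tao.
On the asymptotic behavior of large radial data for a focusing
non-linear Schr\"odinger equation. arXiv:math/0309428.

\bibitem{VdM} M.~Van de Moortel.
Stability and instability of the sub-extremal Reissner--Nordstr\"om
black hole interior for the Einstein--Maxwell--Klein--Gordon equations
in spherical symmetry. \emph{Comm. Math. Phys.} 360 (2018).

\bibitem{Zuazua} E.~Zuazua.
Exact controllability for semilinear wave equations in one space
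dimension. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10
(1993).

\end{thebibliography}

\end{document}
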